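\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defin}[prop]{Definition}
\newtheorem{nota}[prop]{Notation}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corol}{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\boldsymbol\Gamma}
\newcommand{\ug}{\underline g}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Spl}{\mathrm{Spl}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rem}{\medskip\noindent\textit{Remark.~}}

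\begin{document}

\title[Galois irreducibility implies bounded torsion]{Galois irreducibility implies uniformly bounded torsion for compact unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyer proved that the cohomology of a KHT Shimura variety is free after localization at a maximal ideal with irreducible residual Galois representation, provided that $[F(\zeta_l):F]>d$. We prove, without localizing and for every $l$, that the torsion is killed by a fixed power of each of the Hecke operators which cut out the reducible locus. The exponent is independent of $l$, of the level and of the weight, and the signature is arbitrary. For KHT varieties we prove a finer statement, degree by degree, with an exponent which is also independent of the CM field.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In the complex cohomology of a compact unitary Shimura variety, only non tempered automorphic representations appear outside the middle degree. According to Arthur's description, their Galois representations have two constituents which differ by a Tate twist. With $\Z_l$-coefficients there are also torsion classes, cf.\ \cite{Bo3}, and one expects them to obey the same constraint.

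Let $\Sh_K$ be such a variety, of dimension $D$, attached to a similitude group $G$ in $d\geq2$ variables over a CM field $F$. The groups we allow are listed in \S\ref{sh}; they include those of Kottwitz--Harris--Taylor (KHT) type, for which $D=d-1$. The cohomology localized at a maximal ideal $\mathfrak m$ is known to be free under two kinds of hypotheses on the residual representation $\overline\rho_{\mathfrak m}$ of $\Gamma=\mathrm{Gal}(\overline F/F)$.
\begin{itemize}
\item The first is genericity at an auxiliary prime. This is due to Boyer \cite{Bo1} and Caraiani--Scholze \cite{CS}, with extensions in \cite{Ko2,HL,DHKZ,YZ}.
\item The second is irreducibility. For KHT varieties there are partial results in \cite{EG,Ko1}, and the main theorem of Boyer \cite{Bo2} gives freeness when $\overline\rho_{\mathfrak m}$ is irreducible and $[F(\zeta_l):F]>d$.
\end{itemize}
These theorems say nothing at the ideals where torsion does occur. There the closest result is that of A'Campo, Hevesi, Thorne and Whitmore \cite[\S2]{AHTW}. For $U(n,n)$, they kill the cohomology below the middle degree by a power of an operator which measures genericity at one prime. We show that the operators which measure global irreducibility kill the torsion, with a uniform exponent.

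Let $\HH^S$ be the abstract Hecke $\Z_l$-algebra outside a finite set $S$, and $\T^S$ its completion along all cohomological automorphic representations. Every $g\in\Gamma$ has a characteristic polynomial $P_g\in\T^S[X]$, cf.\ \S\ref{det}. Let $\kappa:\Gamma\to\Z_l^\times$ be the inverse of the cyclotomic character.

An \emph{invariant} of $\ug=(g_1,\dots,g_n)$ is a polynomial $f$, with integer coefficients, in the $\kappa(g_i)^{\pm1}$ and the coefficients of the characteristic polynomials of words in the $g_i^{\pm1}$. It has a value $f(\ug)\in\T^S$ for $\ug\in\Gamma^n$. It also has a value at each pair $(\rho,\kappa)$ made of a $d$-dimensional representation and a character of the free group on $n$ letters, over any algebraically closed field. We say that $f$ is
\begin{itemize}
\item \emph{Eisenstein} if it vanishes whenever $\rho^{ss}$ contains $\tau\oplus\tau\chi$ for some $\tau\neq0$ and some character $\chi$;
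\item \emph{$k$-Eisenstein} if it vanishes whenever $\rho^{ss}$ contains $\tau\oplus\tau\kappa\oplus\dots\oplus\tau\kappa^k$ for some $\tau\neq0$.
\end{itemize}
The basic Eisenstein invariant is the discriminant
\[
\delta(g_1,\dots,g_{d^2})=\det\bigl(\tr(g_ig_j)\bigr).
\]
By Burnside's theorem, $\rho$ is irreducible if and only if some $\delta(\ug)$ is non zero.

For $a\in\T^S$ and an $\HH^S$-module $H$, we say that \emph{$a^N$ kills $H$} if $T^NH=0$ for all $T\in\HH^S$ close enough to $a$. Below, $M$ is any finite $\Z_l$-module with a smooth action of $K_S$, and $V_\xi$ is any stable $l$-adic lattice in an algebraic representation of $G$.

\begin{thmA}
Let $f$ be an Eisenstein invariant. There is an integer $N$, depending only on $G$ and $f$, such that for all $l$, $S$, $K$, $M$, $\xi$ and $\ug$, the element $f(\ug)^N$ kills
\begin{itemize}
\item the groups $H^i(\Sh_K,M)$ for $i\neq D$;
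\item the torsion submodule of $H^i(\Sh_K,V_\xi)$ for every $i$.
\end{itemize}
\end{thmA}

\begin{corol}
Let $N$ be the exponent attached to $f=\delta$.
\begin{enumerate}
\item If $\overline\rho_{\mathfrak m}$ is irreducible, then $H^*(\Sh_K,V_\xi)_{\mathfrak m}$ is free and concentrated in degree $D$.
\item Let $\OO$ be the ring of integers of a local field of residue characteristic $l$, with uniformizer $\varpi$. Let $\rho:\Gamma\to GL_d(\OO)$ be continuous and absolutely irreducible over the fraction field, and let $c$ be the least valuation of the $\delta(\ug)$ at $\rho$. For any level $K$, any finite $\OO[K_S]$-module $M$ and any $i\neq D$, a class of $H^i(\Sh_K,M)$ with the Hecke eigenvalues of $\rho$ is killed by $\varpi^{Nc}$.
\item The $\delta(\ug)^N$ kill the completed cohomology in degrees $\neq D$, at all tame levels at once.
\end{enumerate}
\end{corol}

Part (1) is Boyer's theorem, without its hypothesis on $l$ and in any signature. It corresponds to $c=0$ in part (2), where in general $\overline\rho$ may even be trivial. For KHT varieties we can say more.

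\begin{thmB}
Let $k\geq1$ and let $f$ be a $k$-Eisenstein invariant. There is an integer $N$, depending only on $d$, $k$ and $f$, with the following property. For every KHT variety of dimension $d-1$, over any $F$, and for all $l$, $S$, $K$, $M$ and $\ug$, the element $f(\ug)^N$ kills $H^i(\Sh_K,M)$ whenever $|i-(d-1)|\geq k$. If $l=2$, we assume here that $2M=0$ or that the $g_j$ fix $\sqrt{-1}$.
\end{thmB}

In particular, for KHT varieties and odd $l$, the exponent in the corollary depends only on $d$.

\rem One would like to take $N=1$, and we do not know whether this is possible. Our exponent comes from a compactness argument and is not explicit. It applies to each $f(\ug)$ separately, and not to the ideal which they generate.

\medskip
The proof has four steps.

(1) The Newton stratification at an unramified place gives an identity satisfied by each single element of $\Gamma$, cf.\ \S\ref{newton}. This is not enough, since in an irreducible linear group every element may have a repeated eigenvalue.

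(2) If no exponent works, the product of a sequence of counterexamples gives a representation $\rho$, over a large field, at which $f(\ug)\neq0$.

(3) We deform $\rho$ by allowing ramification at auxiliary places. The main point is Lemma \ref{unobs}: there is a direction of ramification along which no cohomology class is obstructed, and it involves a number of places independent of the size of the cohomology.

(4) The Zariski closure of the new image contains many cocharacters with weights $0$ and $1$. For such a group the identities of step (1) force $f(\ug)=0$.

The parahoric Taylor--Wiles places and their resultants are taken from Thorne \cite{Th}, who builds on \cite{Pa,NT}. Ultrafilters were brought into patching by Scholze \cite{Sc2}. Moving to a point with a larger Galois image is an idea of Skinner and Wiles \cite{SW}, and step (4) is in the spirit of Serre \cite{Se}.

\section{Recalls}

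\subsection{Representations of $GL_d(\Q_p)$}\label{loc}

Let $p\neq l$ and $U=GL_d(\Z_p)$. Let $T_i$ be the double coset of the diagonal matrix with $i$ entries $p^{-1}$ and $d-i$ entries $1$, and put
\[
P(X)=\sum_{i=0}^d(-1)^ip^{i(i-1)/2}\,T_i\,X^{d-i}.
\]
For an irreducible $\overline\Q_l$-representation $\pi$, let $r(\pi)$ be the semisimple representation of the Weil group attached to $\pi^\vee\otimes|\det|^{(1-d)/2}$. Then $P$ acts on $\pi^U$ by the characteristic polynomial of Frobenius in $r(\pi)$. Our Frobenius elements are geometric.

\begin{nota}
For $1\leq a\leq d$, let $U_0\subset U$ be the parahoric subgroup of type $(a,d-a)$. Let $U_1$ be the kernel of the map $U_0\to\F_p^\times$ given by the determinant of the first block. Let $Z_a$ be the polynomial ring over $\Z$ in the coefficients of two monic polynomials $P'$ and $P''$ of degrees $a$ and $d-a$, and let $R\in Z_a$ be their resultant.
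\end{nota}

The coefficients of $P'P''$ make $Z_a$ a finite free $Z_d$-algebra, and $Z_a[1/R]$ is \'etale over $Z_d$. Let $V$ be a smooth $\Z_l[GL_d(\Q_p)]$-module. The projection to the Jacquet module identifies $V^{U_1}$ with the invariants under $U_1\cap(GL_a\times GL_{d-a})$. Using the uniformizer $p$, the Hecke algebra of this subgroup is the tensor product of $\Z_l[\F_p^\times]$ and of the spherical algebras of the two blocks. So $Z_a[\F_p^\times]$ acts functorially on $V^{U_1}$. Here $P'$ and $P''$ act by the Hecke polynomials of the blocks, with roots rescaled by powers of $p$ so that $P'P''=P$ on $V^U$. We refer to \cite[\S\S2--3]{Th} for these operators and for the idea of the next lemma.

\begin{lemma}\label{res}
If $(p-1)V=0$, there is a functorial map $V^{U_0}\to V^U\otimes_{Z_d}Z_a$ whose two composites with the natural map $V^U\otimes_{Z_d}Z_a\to V^{U_0}$ are multiplication by $R$.
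\end{lemma}

\begin{proof}
By Bernstein's presentation, the Iwahori--Hecke algebra acts through $\Z[x_1^{\pm1},\dots,x_d^{\pm1}]\rtimes\mathfrak S_d$. On $V^{U_0}$ we have $P'=\prod_{i\leq a}(X-x_i)$ and $P''=\prod_{j>a}(X-x_j)$. The trace $V^{U_0}\to V^U$ is the sum of the $s\in\mathfrak S_d/(\mathfrak S_a\times\mathfrak S_{d-a})$. Write
\[
\prod_{i\leq a<j}(x_i\otimes1-1\otimes x_j)=\sum_\nu b_\nu\otimes b'_\nu\in Z_a\otimes Z_a.
\]
Then $\sum b_\nu s(b'_\nu)$ is $R$ for the trivial coset $s$ and $0$ for the others. So $y\mapsto\sum\tr(b'_\nu y)\otimes b_\nu$ has the required property.
\end{proof}

Let $\phi$ be a Frobenius element with Artin symbol $p$. Let $\sigma\mapsto\langle\sigma\rangle$ be the surjection from the inertia group to $\F_p^\times$ given, up to inversion, by class field theory. For $\pi$ irreducible and $\sigma$ in the inertia group, we have on $\pi^{U_1}$
\begin{equation}\label{lgc}
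\begin{aligned}
\det(X-r(\pi)(\sigma))&=(X-\langle\sigma\rangle)^a(X-1)^{d-a},\\
\det(X-r(\pi)(\phi\sigma))&=\langle\sigma\rangle^aP'(X/\langle\sigma\rangle)\,P''(X).
\end{aligned}
\end{equation}
Indeed the left sides come from the Bernstein centre, which acts on a Jacquet module through the Bernstein centre of the Levi subgroup.

\subsection{Compact unitary Shimura varieties}\label{sh}

Let $F=F^+E$, with $F^+$ totally real and $E$ imaginary quadratic. Let $B$ be a central simple $F$-algebra of dimension $d^2$ with an involution of the second kind. Let $G/\Q$ be an associated similitude group as in \cite[I.7]{HT}, but of any signature. We assume one of the following:
\begin{itemize}
\item $B$ is a division algebra, split or a division algebra at each finite place;
\item $B=M_d(F)$, and the signature is definite at some real place.
\end{itemize}
For $K$ neat, the PEL variety $\Sh_K$ is then smooth and projective. The \emph{KHT varieties} are those of \cite{HT}. They belong to the first case, have signature $(1,d-1)$ at one real place and $(0,d)$ at the others, and are defined over $F$.

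If $p=uu^c$ splits in $E$ and $B$ is split above $p$, then $G(\Q_p)=\Q_p^\times\times\prod_{v|u}GL_d(F_v)$. When $F_v=\Q_p$, we always embed $GL_d(F_v)$ by $g\mapsto(\det g,g,1,\dots,1)$. This absorbs the similitude character.

\begin{defin}
A \emph{datum} is a tuple $\XX=(G,l,S,K,M)$. Here $S$ is a finite set of primes containing $l$ and those ramified in $F$ or $G$. The group $K=K_SK^S$ is neat and hyperspecial outside $S$, and $M$ is a finite $\Z_l$-module with a smooth action of $K_S$. We put $H^i(\XX)=H^i(\Sh_K(\mathbb C),M)$.
\end{defin}

Let $C^\bullet$ be the direct limit over $K$ of the singular cochain complexes of the $\Sh_K(\mathbb C)$ with coefficients in $\Z_l$. It is a complex of smooth $G(\mathbb A^\infty)$-modules, and $(C^\bullet\otimes M)^K$ computes the finite groups $H^i(\XX)$. So the functorial constructions of \S\ref{loc} apply to cohomology.

\subsection{Hecke algebras and Galois determinants}\label{det}

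Let $\Spl^S$ be the set of places of $F$ of degree one which are not above $S$. For $v\in\Spl^S$ we write $T_{v,i}$ and $P_v$ for the objects of \S\ref{loc}. The $T_{v,i}$ and $T_{v,d}^{-1}$ generate the $\Z_l$-algebra $\HH^S$. By Chebotarev's theorem, the Frobenius elements at these places are dense in $\Gamma$.

To a cohomological automorphic representation $\pi$ of $G$ is attached a continuous $\rho_\pi:\Gamma\to GL_d(\overline\Q_l)$, whose restriction to the Weil group at each $v\in\Spl^S$ has semisimplification $r(\pi_v)$. This follows from base change (\cite[VI.2.1]{HT}, \cite[App.~A]{Fa}, \cite{Sh}), the description of the discrete spectrum of $GL_d$, and \cite[VII.1.9]{HT}, \cite{CH}.

Let $Q\subset\Spl^S$ be a finite set of places with distinct residue characteristics, each provided with an integer $a_w$. Let $K_0(Q)$ and $K_1(Q)$ be obtained by putting $U_0$ and $U_1$ at these places, and set
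\[
\HH_Q=\HH^{S\cup Q}\otimes\bigotimes_{w\in Q}Z_{a_w}[\F_w^\times].
\]
Here $S\cup Q$ means that the residue characteristics are added to $S$. Give $\HH_Q$ the weakest topology for which it acts continuously on all the $\overline\Q_l$-spaces $(\pi^\infty)^{K_1(Q)}$, for $\pi$ cohomological and $K_S$ arbitrary. Its completion $\T_Q$ is profinite, and $\T^S=\T_\emptyset$.

By \cite[Ex.~2.32]{Ch}, the $\rho_\pi$ glue to a continuous $d$-dimensional determinant of $\Gamma$ with values in $\T_Q$. Its characteristic polynomials $P_g$ satisfy $P_{\Frob_v}=P_v$ outside $S\cup Q$, and are given by the right sides of \eqref{lgc} at $w\in Q$. We use the following facts from \cite[\S\S1--2]{Ch}. A determinant is determined by the $P_g$. The Cayley--Hamilton identity holds modulo its kernel. Over an algebraically closed field it comes from a unique semisimple representation, which has the same kernel in the group algebra.

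\begin{prop}\label{nil}
Let $M$ be a finite $\Z_l$-module with a smooth action of $K_S\times\prod_{w\in Q}\F_w^\times$. There is an open ideal $\mathfrak a\subset\HH_Q$ such that $\mathfrak a^{2D+1}$ kills $H^*(\Sh_{K_0(Q)},M)$.
\end{prop}

\begin{proof}
By \cite[Thm.~IV.3.1]{Sc1}, the prime to $l$ Hecke algebra acts continuously on completed cohomology modulo $l^m$, for the topology defined by sections of high powers of the Hodge line bundle. (It is stated there for connected Shimura data; the proof is the same for $G$.) These sections generate cohomological representations. So every class in $\widetilde H^b=\varinjlim_{K'_S}H^b(\Sh_{K'_1(Q)},M)$ is killed by an open ideal. The same then holds for the terms $H^a(K_S\times\prod\F_w^\times,\widetilde H^b)$ of the Hochschild--Serre spectral sequence. Its abutment is finite, with at most $2D+1$ graded pieces in each degree.
\end{proof}

\rem Poincar\'e duality exchanges $H^i(\Sh_K,M)$ and $H^{2D-i}(\Sh_K,M^\vee)$, and transposes the Hecke operators. Transposition is continuous on $\HH^S$, since it corresponds to $\pi\mapsto\pi^\vee$, and it replaces $\rho$ by $\rho^\vee\kappa^{d-1}$. This preserves the class of Eisenstein invariants and that of $k$-Eisenstein invariants. Moreover, for $m$ large, the torsion of $H^i(\Sh_K,V_\xi)$ is a submodule of $H^i(\Sh_K,V_\xi/l^m)$ and a quotient of $H^{i-1}(\Sh_K,V_\xi/l^m)$. So \emph{it suffices to prove Theorems A and B for $H^i(\XX)$ with $i<D$}.

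\section{About the Newton strata}\label{newton}

\subsection{The case of KHT varieties}

For $k=0$ the next statement is the congruence relation of Wedhorn \cite{We}. At the level of eigenvalues it is due to Boyer, cf.\ \cite{Bo1} and \cite[Thm.~1.3]{Ko1}. We need it as an exact identity.

\begin{prop}\label{chain}
Let $\XX$ be a KHT datum, let $v\in\Spl^S$ be above $p$, and let $i\leq d-1-k$. Then $\prod_{j=0}^k(X-p^j\Frob_v)$ divides $P_v(X)$ in $\End(H^i(\XX))[X]$.
\end{prop}

\begin{proof}
By \cite[III.4]{HT}, $\Sh_K$ has a smooth projective model $\mathfrak X$ over $\Z_p$, with a universal abelian scheme $A$. The group $A[v^\infty]$ is a power of a one-dimensional $p$-divisible group $\mathcal G$ of height $d$, and the other factors of $A[u^\infty]$ are \'etale. Let $X^{=h}$ and $X^{\geq h}$ be the loci of the geometric special fibre where the connected part of $\mathcal G$ has height $h$, respectively at least $h$. The stratum $X^{=h}$ is smooth and affine of dimension $d-h$, cf.\ \cite{Bo1}, so $H^i_c(X^{=h},M)=0$ for $i<d-h$. Hence $H^i(\XX)$ injects into $H^i(X^{\geq k+1},M)$, and we prove the divisibility there.

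Let $\mathfrak X_1\to\mathfrak X$ classify Drinfeld level structures $\alpha:\F_p^d\to\mathcal G[p]$, so that $\mathfrak X=\mathfrak X_1/GL_d(\F_p)$. A subspace $W\subset\F_p^d$ of dimension $n$ defines a subgroup $C_W\subset\mathcal G[p]$ of order $p^n$, and so an isogeny $A\to A_W$ of multiplier $p^n$. We get two maps $c_1,c_2:\mathfrak X_1/\mathrm{Stab}(W)\to\mathfrak X$, given by $A$ and $A_W$, and an isomorphism $c_2^*M\simeq c_1^*M$. Summing over $GL_d(\F_p)/\mathrm{Stab}(W)$ defines a trace $c_{1*}c_1^*M\to M$. This correspondence induces $T_{v,n}$ on the generic fibre, and it restricts to $X^{\geq k+1}$. Similarly $\Frob_v$ is induced by the Frobenius isogeny of $A$.

Any integral linear combination of operators $T_{v,n}\Frob_v^m$ is therefore induced by a map of sheaves $\mathrm{pr}_{1*}\mathrm{pr}_2^*M\to M$. Here $\mathrm{pr}_1$ and $\mathrm{pr}_2$ are the projections from the union of the supports in $X^{\geq k+1}\times X^{\geq k+1}$, and $\mathrm{pr}_1$ is finite. The stalk of this map at a geometric point $x$ is given by a formal sum of isogenies with source $A_x$. If all these sums vanish, the operator is zero.

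Let $x\in X^{=h}$ with $h\geq k+1$, so that $\ker\alpha$ has dimension $h$ at a point above $x$. Write $\Phi$ for composition with Frobenius. Write $\mathsf E_b$ for the sum of the isogenies of multiplier $p^b$ defined by the \'etale subgroups of order $p^b$ of $\mathcal G_x[p]$. If $W\cap\ker\alpha$ has dimension $a$, then $C_W$ is the product of $\alpha(W)$ and of the kernel of the $a$-th power of Frobenius. Counting the $W$ with given $a$ and $\alpha(W)$, the stalk of $T_{v,n}$ is
\[
\sum_{a+b=n}\binom{h}{a}_{\!p}\,p^{(h-a)b}\,\Phi^a\mathsf E_b.
\]
By the $p$-binomial formula, the stalk of $P_v(X)$ is
\[
\prod_{j=0}^{h-1}(X-p^j\Phi)\cdot\sum_b(-1)^bp^{b(b-1)/2+hb}\,\mathsf E_b\,X^{d-h-b}.
\]
So the remainder of $P_v$ on division by $\prod_{j=0}^k(X-p^j\Frob_v)$ has zero stalks.
\end{proof}

\subsection{The case of an arbitrary signature}

\begin{nota}
For a monic polynomial $P$ with roots $\alpha_1,\dots,\alpha_d$ and a scalar $c$, put
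\[
\Delta_1(P,c)=\prod_{i\neq j}(\alpha_i-c\alpha_j)(\alpha_i^{d!}-\alpha_j^{d!}),\qquad
\Delta_2(P,c)=(c^{d!}-1)^d\prod_{i\neq j}(\alpha_i-c\alpha_j).
\]
\end{nota}

The following proof is that of Koshikawa \cite{Ko2}, made quantitative in the manner of \cite[\S2]{AHTW}. The operator of \cite{AHTW} is of the type $\Delta_2$. We also need $\Delta_1$, which remains useful when $p$ is close to $1$ in $\Z_l$.

\begin{prop}\label{gen}
There is an integer $N_0$, depending only on $G$, with the following property. Let $p\notin S$ be totally split in $F$, let $u|p$ be a place of $E$, and let $\epsilon\in\{1,2\}$. Then $\prod_{v|u}\Delta_\epsilon(P_v,p)^{N_0}$ kills $H^i(\XX)$ for $i<D$.
\end{prop}

\begin{proof}
Put $\Delta=\prod_{v|u}\Delta_\epsilon(P_v,p)$. Transposition changes it by a unit. By the Hochschild--Serre spectral sequence and then duality, it suffices to treat the constant coefficients $\Lambda=\Z_l[\sqrt p]/l^m$ in degrees $i>D$.

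We use Mantovan's formula in the form \cite[Thm.~7.1]{Ko2}, whose proof applies to $\Lambda$; see also \cite[\S8]{DHKZ}. The complex $R\Gamma(\Sh_K,\Lambda)$ has a Hecke equivariant filtration indexed by the Newton strata $b$. Up to shift and twist, its graded pieces are
\[
R\Gamma(\mathrm{Ig}^b,\Lambda)\otimes^L_{J_b(\Q_p)}R\Gamma_c(\mathcal M_b,\Lambda),
\]
where $\mathrm{Ig}^b$ is the Igusa variety and $\mathcal M_b$ is the local Shimura variety of hyperspecial level. The piece for the ordinary $b$ is the cohomology of the ordinary locus of the special fibre, cf.\ \cite[\S\S6--7]{Ko2}. This locus is affine, so this piece lies in degrees $\leq D$. The number of strata is bounded, and $R\Gamma_c(\mathcal M_b,\Lambda)$ lies in degrees $[0,2D]$. It is therefore enough to show that $\Delta$ kills each $H^j_c(\mathcal M_b,\Lambda)$ when $b$ is not ordinary.

By \cite[IX.3, IX.5.2, IX.7.1]{FS}, the ring of invariant functions on $L$-parameters over $\Z_l[\sqrt p]$ acts on these groups, and the action can be computed in two ways, cf.\ \cite[\S4]{Ko2}. It is given by the Hecke operator obtained by restriction to unramified parameters. It is also given by a homomorphism to the Bernstein centre of $J_b(\Q_p)$. This centre embeds in the one over $\overline\Q_l$, which is reduced. So a function acts by zero if it vanishes at the parameters of all irreducible $\overline\Q_l$-representations of $J_b(\Q_p)$.

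By \cite[Thm.~1.0.3]{HKW}, these are the usual parameters, up to an unramified twist on each factor. Since $b$ is not ordinary, $J_b$ has a factor which is a general linear group over a non commutative division algebra. So, for some $v$, the component $\varphi_v$ of such a parameter contains either $\tau\oplus\tau(1)$ or an irreducible representation of dimension $n\geq2$.

Define a function to be zero outside the open and closed locus of tame parameters, and to be $\prod_v\Delta_1(\det(X-\varphi_v(\phi)),p)$ on this locus. In a tame irreducible representation of dimension $n$, the characteristic polynomial of $\phi$ has the form $X^n-c$. So this function vanishes at all the above parameters, which settles the case $\epsilon=1$.

For $\epsilon=2$, use $\Delta_2$ and replace its factor $(p^{d!}-1)^d$ by the determinant of $\sum_{0\leq j<p^{d!}-1}\varphi_v(\sigma)^j$, where $\sigma$ generates tame inertia. This changes nothing on unramified parameters. The eigenvalues of $\varphi_v(\sigma)$ have order dividing $p^{d!}-1$, so the determinant vanishes as soon as one of them is not $1$.
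\end{proof}

\section{Irreducibility implies bounded torsion}

We argue by contradiction. In \S\ref{pts} a sequence of counterexamples is turned into a single representation over a field. In \S\S\ref{tw}--\ref{sat} we enlarge its image, and in \S\ref{img} we describe the result. The contradiction with \S\ref{newton} is obtained in \S\ref{fin}.

\subsection{Families and their points}\label{pts}

A \emph{family} $\XX=(\XX_j)_{j\in J}$ is a collection of data with the same $d$ and $D$. We put
\[
H^i(\XX)=\prod_jH^i(\XX_j),\quad \mathbf H=\prod_j\HH^{S_j},\quad \bG=\prod_j\Gamma_j,\quad \bG_\infty=\prod_j\ker\kappa_j.
\]

\begin{defin}
A \emph{point of degree $i$} of the family is a homomorphism $\lambda:\mathbf H\to\Omega$ to an algebraically closed field such that $\ker\lambda\supset\Ann(x)$ for some $x\in H^i(\XX)$. We also require that the characteristic of $\Omega$ kills every $M_j$.
\end{defin}

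Choose ideals $\mathfrak a_j$ as in Proposition \ref{nil}. Their product acts nilpotently on $H^*(\XX)$, so $\lambda$ factors through $\prod\HH^{S_j}/\mathfrak a_j$. The product of the determinants then gives a semisimple representation and a character
\[
\rho:\bG\to GL(V)=GL_d(\Omega),\qquad\kappa:\bG/\bG_\infty\to\Omega^\times.
\]
They do not change if we shrink the $\mathfrak a_j$. The idempotents of $\mathbf H$ sent to $1$ by $\lambda$ define an ultrafilter on $J$, to which the words ``almost all $j$'' refer. Both $\rho$ and $\kappa$ factor through the corresponding ultraproduct of the $\Gamma_j$.

\begin{lemma}\label{start}
Let $J\subset\mathbb N$ be infinite. Suppose that for every $N\in J$ the element $f(\ug_N)^N$ does not kill $H^i(\XX_N)$. Then, after possibly changing the $M_N$, the family has a point of degree $\leq i$ at which $f(\ug)\neq0$. If this point has characteristic zero, the $M_N$ are unchanged.
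\end{lemma}

\begin{proof}
Choose $T_N\equiv f(\ug_N)$ modulo $\mathfrak a_N$, and $x_N$ with $T_N^Nx_N\neq0$. No power of $T=(T_N)$ kills $x=(x_N)$. So some prime $\mathfrak p$, minimal over $\Ann(x)$, does not contain $T$. If its residue characteristic is zero, we are done.

Otherwise let $\ell$ be this characteristic. By minimality $H^i(\XX)_{\mathfrak p}[\ell]\neq0$. Now $H^i(M)[\ell]$ is a quotient of the $i$-th hypercohomology group of the complex $M\xrightarrow{\ell}M$. That group is an extension of subquotients of $H^i(M[\ell])$ and $H^{i-1}(M/\ell)$. So we replace $M_N$ by $M_N[\ell]\oplus M_N/\ell$.
\end{proof}

\subsection{Unobstructed ramification}\label{tw}

Fix integers $a_1,\dots,a_b$ in $[1,d]$. Put $Z=\bigotimes_\nu Z_{a_\nu}$ and $Y=Z_d^{\otimes b}\subset Z$, and write $R\in Z$ for the product of the resultants. Let $\Sigma_r\subset Z^{\otimes r}$ be the preimage of the set of powers of $R$ under multiplication.

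Fix also a non principal ultrafilter $\mathcal V$ on $\mathbb N$. Let $\mathcal V^r$ be the ultrafilter on $\mathbb N^r$ given by the iterated limit $\lim_{n_1}\cdots\lim_{n_r}$. Any projection $\mathbb N^r\to\mathbb N^{r'}$ which keeps the order of the coordinates sends $\mathcal V^r$ to $\mathcal V^{r'}$.

\begin{defin}
An \emph{auxiliary system} for a family consists, for each $j$, of sequences of places $w_1(n),\dots,w_b(n)$ of degree one of $F_j$. Their residue characteristics must be pairwise distinct, and must tend to $1$ in $\Z_{l_j}$ as $n\to\infty$. We attach to $w=w_\nu(n)$ the integer $a_\nu$ and a generator $\gamma_w$ of $\F_w^\times$.
\end{defin}

For $\mathbf n\in\mathbb N^r$ let $Q_j(\mathbf n)$ be the set of all $w_\nu(n_\mu)$. A \emph{test module} is a $\Z[t_1,\dots,t_r]$-module $L$, finite free over $\Z$, on which the $t_\mu$ are nilpotent. It is an iterated extension of copies of $\Z$. The operators $1+t_\mu$ have $l_j$-power order on $M_j\otimes L$. So, for $\mathcal V^r$-almost all $\mathbf n$, we can let $\gamma_w$ act on this module by $(1+t_\mu)^{-1}$ for $w=w_\nu(n_\mu)$. The Hecke operator $\gamma_w$ then acts on cohomology by $1+t_\mu$. Put
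\[
\DD_r^*(L)=\Sigma_r^{-1}\prod_j\ \prod_{\mathcal V^r}H^*\bigl(\Sh_{K_{j,0}(Q_j(\mathbf n))},M_j\otimes L\bigr),
\]
where the second product is the ultraproduct over $\mathbf n$. Short exact sequences of test modules give long exact sequences.

Let $\overline{\mathbf H}$ be the product of the images of the $\HH^{S_j}$ in the finite rings $\End H^*(\XX_j)$. In each factor the polynomial $P_{w_\nu(n)}$ is constant for $\mathcal V$-almost all $n$. This defines a homomorphism $Y\to\overline{\mathbf H}$.

\begin{lemma}\label{old}
For $r\geq1$ we have $\DD^*_r(\Z)=H^*(\XX)\otimes_YZ[1/R]$. Given an increasing map $\{1,\dots,r'\}\to\{1,\dots,r\}$ and a test module $L$ in $r'\geq1$ variables, the pullback $\DD^*_{r'}(L)\to\DD^*_r(L)$ is an isomorphism, compatible with this identification. Here the other variables act by zero.
\end{lemma}

\begin{proof}
Apply Lemma \ref{res} at each place of $Q_j(\mathbf n)$. The element $R^{\otimes r}$ lies in $\Sigma_r$, the ring $Z$ is finite free over $Y$, and a finite group is its own ultrapower. Hence
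\[
\DD^*_r(\Z)=H^*(\XX)\otimes_Y\Sigma_r^{-1}(Z\otimes_Y\dots\otimes_YZ).
\]
As $Z[1/R]$ is \'etale over $Y$, the diagonal is open and closed once $R^{\otimes r}$ is inverted. So the localized ring is $Z[1/R]$. The second statement follows by induction on the rank of $L$.
\end{proof}

The doubling in the next proof is modelled on the Prouhet--Thue--Morse sequence.

\begin{lemma}\label{unobs}
For every $s\geq1$ there are an integer $r$, a ring of cyclotomic integers $\Lambda$, and elements $c_1=1,c_2,\dots,c_r\in\Lambda$ with the following property. View $\Lambda_s=\Lambda[t]/(t^s)$ as a test module by $t_\mu=c_\mu t$. Then, for every family and every auxiliary system, the map $\DD^*_r(\Lambda_s)\to\DD^*_r(\Lambda)$ is surjective in all degrees.

Moreover the map $\DD^*_r(\Lambda)\to\DD^*_r(\Lambda_s)$ induced by $t^{s-1}$ is then injective.
\end{lemma}

\begin{proof}
Surjectivity implies, by induction on $s'\leq s$, that $\DD^*_r(\Lambda_s)\to\DD^*_r(\Lambda_{s'})$ is surjective. The case $s'=s-1$ gives the last statement. It also shows that the kernel of $\DD^*_r(\Lambda_s)\to\DD^*_r(\Lambda)$ is $t\DD^*_r(\Lambda_s)$.

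We prove surjectivity by induction on $s$, the case $s=1$ being trivial. Suppose that $(r,\Lambda,c)$ works for $s$. Enlarge $\Lambda$ so that it contains $\zeta$ with $\zeta^s=-1$; this is harmless, as the extension is free. The connecting map $\DD^i_r(\Lambda_s)\to\DD^{i+1}_r(\Lambda)$ of the sequence $0\to\Lambda\to\Lambda_{s+1}\to\Lambda_s\to0$ kills multiples of $t$. So it factors through a map
\[
o:\DD^i_r(\Lambda)\to\DD^{i+1}_r(\Lambda).
\]

Now use $2r$ variables, acting by $t_\mu=c_\mu t'$ and $t_{r+\mu}=c_\mu t''$ on
\[
L=\Lambda[t',t'']/I,\qquad \widetilde L=\Lambda[t',t'']/(t',t'')I,\qquad I=\bigl((t')^s,(t'')^s\bigr).
\]
Let $x\in\DD^i_{2r}(\Lambda)=\DD^i_r(\Lambda)$. By the induction hypothesis and Lemma \ref{old}, it lifts to $\DD^i_{2r}(L/t'')$. Next apply the induction hypothesis to the family indexed by the pairs $(j,\mathbf n)$, with levels $K_{j,0}(Q_j(\mathbf n))$, coefficients $M_j\otimes\Lambda_s$ and the same sequences of places. Passing to the ultraproduct over $\mathbf n$ and inverting $\Sigma_{2r}$, we find that
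\[
\DD^i_{2r}(\Lambda_s\otimes_\Z\Lambda_s)\to\DD^i_{2r}(\Lambda_s\otimes_\Z\Lambda)
\]
is surjective. Map $L/t''=\Lambda_s$ to $\Lambda_s\otimes_\Z\Lambda$, lift, and project to $\Lambda_s\otimes_\Lambda\Lambda_s=L$. This gives a lift $y\in\DD^i_{2r}(L)$ of $x$.

Consider the sequence $0\to\Lambda(t')^s\oplus\Lambda(t'')^s\to\widetilde L\to L\to0$. The two components of the boundary of $y$ are computed by setting $t''=0$, respectively $t'=0$. By Lemma \ref{old}, both are equal to $o(x)$. Finally map $\widetilde L$ to $\Lambda_{s+1}$ by $t'\mapsto t$ and $t''\mapsto\zeta t$. The image of $y$ in $\DD^i_{2r}(\Lambda_s)$ has boundary $(1+\zeta^s)o(x)=0$, so it lifts to $\Lambda_{s+1}$. Thus the sequence $(c_1,\dots,c_r,\zeta c_1,\dots,\zeta c_r)$ works for $s+1$.
\end{proof}

\subsection{Saturated points}\label{sat}

\begin{defin}
For a point $\lambda$, let $\mathcal A(\lambda)\subset\End(V)$ be the algebra generated by the projectors onto the generalized eigenspaces of the $\rho(g)$, for $g\in\bG_\infty$. An idempotent $e$ is \emph{toric} if $1+(z-1)e$ is the semisimple part of $\rho(\sigma)$, for some $\sigma\in\bG_\infty$ and some $z\in\Omega^\times$ of infinite order. The point is \emph{saturated} if the toric idempotents generate $\mathcal A(\lambda)$.
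\end{defin}

A \emph{refinement} of a family is obtained by repeating its members and changing $S$, $K$ and $M$. Elements of $\bG$ pull back to any refinement.

\begin{prop}\label{satur}
Suppose that a family has a point of degree $i$ at which $f(\ug)\neq0$. Then some refinement has a saturated point of degree $i$, of the same characteristic, at which $f(\ug)\neq0$.

Suppose moreover that the data are KHT and that $i\leq d-1-k$. Then, at this point, there are a non zero $\Omega$-algebra $\mathcal E$ and a homomorphism $\omega:\bG\to\mathcal E^\times$, factoring through the ultraproduct, such that
\begin{equation}\label{div}
\prod_{j=0}^k\bigl(X-\kappa(g)^j\omega(g)\bigr)\ \text{ divides }\ \det(X-\rho(g))\qquad\text{for all }g\in\bG.
\end{equation}
\end{prop}

\begin{proof}
Consider all points of refinements which have degree $i$, have the given characteristic, and satisfy $f(\ug)\neq0$. Choose one with $\dim\mathcal A$ maximal. Call it $\lambda$ and its family $\XX$, and let $x\in H^i(\XX)$ satisfy $\Ann(x)\subset\ker\lambda$.

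(a) \emph{The auxiliary places.} Choose $h_1,\dots,h_b\in\bG_\infty$ and eigenvalues $\alpha_\nu$ of $\rho(h_\nu)$, of multiplicities $a_\nu$, whose projectors $e_\nu$ generate $\mathcal A(\lambda)$. By Chebotarev's theorem there is an auxiliary system, with decomposition groups, such that the elements $\phi$ of \S\ref{loc} at $w_\nu(n)$ tend to $h_{\nu,j}$ in $\Gamma_j$. The composite $Y\to\overline{\mathbf H}\to\Omega$ is given by the characteristic polynomials of the $\rho(h_\nu)$. We extend it to $Z[1/R]$ by $P'_\nu\mapsto(X-\alpha_\nu)^{a_\nu}$.

(b) \emph{The new family.} For each $s$ take $(r,\Lambda,c)$ as in Lemma \ref{unobs}. Let $\XX'$ be the family indexed by the triples $(s,j,\mathbf n)$, with levels $K_{j,0}(Q_j(\mathbf n))$ and coefficients $M_j\otimes\Lambda_s$. For each $(s,j)$ we keep only the $\mathbf n$ whose entries are distinct and large enough for what follows. The ring $\mathcal R=\mathbf H'\otimes Z[t]$ acts on $H^i(\XX')$, with $Z$ acting at the places $w_\nu(n_1)$.

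Define $\lambda_s:\mathcal R\to\Omega$ as follows. Take the component $s$, take its limit along $\mathcal V^r$ in $\overline{\mathbf H}$, and apply $\lambda$. On $Z$ use the map of (a), and send $t$ to $0$.

By Lemma \ref{unobs}, the class $x\otimes1\in\DD^i_r(\Lambda)$ lifts to $\DD^i_r(\Lambda_s)$. After multiplication by an element of $\Sigma_r$, this lift comes from a class $y_s$ in the component $s$ of $H^i(\XX')$. Suppose that $a\in\mathcal R$ satisfies $t^{s-1}ay_s=0$. By the injectivity in Lemma \ref{unobs}, $a$ kills $x\otimes1$. Since $Z[1/R]$ is flat over $Y$, the annihilator of $x\otimes1$ in $\overline{\mathbf H}\otimes_YZ[1/R]$ is generated by $\Ann(x)$. Hence $\lambda_s(a)=0$.

(c) \emph{The new point.} Let $y=(y_s)$, and let $\lambda^*:\mathcal R\to\Omega^*$ be the ultraproduct of the $\lambda_s$ along $\mathcal V$. By (b), no element $t^na$ with $\lambda^*(a)\neq0$ kills $y$. So there is a prime $\mathfrak q\subset\ker\lambda^*$, minimal over $\Ann(y)$, which does not contain $t$. Let $\Omega'$ be an algebraic closure of its residue field. We obtain a point $\lambda':\mathbf H'\to\Omega'$ of degree $i$ and of the same characteristic as $\lambda$. Let $\rho'$ be its representation.

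Extend $\lambda^*$ to a place: it is defined on a valuation ring $\OO$ of $\Omega'$ containing $\mathcal R/\mathfrak q$. This ring contains the prime field, and $t$ is a non zero element of its maximal ideal. So $z=1+t$ has infinite order.

Let $\overline\Gamma_j$ be a finite quotient of $\Gamma_j$ through which the determinant and $\kappa$ factor modulo $\mathfrak a_j$. Let $\bG''\subset\bG'$ consist of the elements whose component at $(s,j,\mathbf n)$ has an image in $\overline\Gamma_j$ depending only on $j$. It surjects onto $\prod\overline\Gamma_j$. On $\bG''$, the determinant of $\rho'$ and the character $\kappa'$ reduce to those of $\lambda$. Indeed, at each index both characteristic polynomials are represented by $P_v$, for a place $v$ whose Frobenius is close enough to the given element. In particular $f(\ug)\neq0$ at $\lambda'$.

(d) \emph{Inertia.} Fix $\nu$. Let $\phi_\nu\in\bG''$ be made of the Frobenius elements at the places $w=w_\nu(n_1)$. Let $\sigma_\nu\in\bG'_\infty$ be made of inertia elements at these places with $\langle\sigma\rangle=\gamma_w$.

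We claim that $\rho'(\phi_\nu)$ and $\rho'(\sigma_\nu)$ commute. At a given index, consider the determinant with values in the image of $\HH_Q$ in the endomorphisms of the cohomology, modulo the ideal of Proposition \ref{nil}. In this ring $(\gamma_w-1)^s=0$ and $l^m=0$, where $l^m$ kills $M_j$. By \eqref{lgc} and Cayley--Hamilton, every inertia element $\sigma$ at $w$ satisfies $(\sigma-1)^{ds}=0$ modulo the kernel. So it satisfies $\sigma^{l^c}=1$, with $c$ depending only on $d$, $s$ and $m$. Inertia thus acts through its tame quotient of order $l^c$. Frobenius centralizes this quotient when $p\equiv1\bmod l^c$, which holds for $n_1$ large. This proves the claim.

By \eqref{lgc}, $\rho'(\sigma_\nu)$ has the eigenvalues $z$ and $1$, with multiplicities $a=a_\nu$ and $d-a$. Let $Q'$ and $Q''$ be the characteristic polynomials of $\rho'(\phi_\nu)$ on the two generalized eigenspaces. Applying \eqref{lgc} to the elements $\phi_\nu\sigma_\nu^n$, we get
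\[
\eta^aQ'(X/\eta)\,Q''(X)=\eta^aP'_\nu(X/\eta)\,P''_\nu(X)
\]
for all $\eta=z^n$, and so identically in $\eta$. Taking $\eta=0$ gives $Q''=P''_\nu$, and then $Q'=P'_\nu$. Since $R$ is a unit of $\OO$, there is $\Theta_\nu\in\OO[X]$ congruent to $1$ modulo $P'_\nu$ and to $0$ modulo $P''_\nu$. Put $e'_\nu=\Theta_\nu(\rho'(\phi_\nu))$. The semisimple part of $\rho'(\sigma_\nu)$ is $1+(z-1)e'_\nu$, so $e'_\nu$ is toric.

(e) \emph{Saturation.} The reduction of $\Theta_\nu(\phi_\nu)\in\OO[\bG'']$ acts on $V\otimes\Omega^*$ by $e_\nu$. Choose words in the $e_\nu$ which form a basis of $\mathcal A(\lambda)$. We claim that the same words in the $e'_\nu$ are linearly independent. A relation could be normalized to have coefficients in $\OO$, one of them a unit. It would give an element of $\OO[\bG'']$ in the kernel of the determinant of $\rho'$. Its reduction would lie in the kernel of the determinant of $\rho$, and so would act by zero, as $\rho$ is semisimple. This contradicts the choice of the words.

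So the $e'_\nu$ generate a subalgebra of $\mathcal A(\lambda')$ of dimension at least $\dim\mathcal A(\lambda)$. By maximality, $\lambda'$ is saturated.

(f) \emph{The KHT case.} The Galois action commutes with $\mathcal R$. Let $\mathcal E_0$ be the image of $\mathcal R[\bG']$ in the endomorphisms of $\mathcal R[\bG']y$. Its annihilator in $\mathcal R$ is $\Ann(y)$. So its localization at $\mathfrak q$ is non zero, and the elements of $\mathfrak q$ are central and nilpotent there. Hence $\mathcal E=\mathcal E_0\otimes_{\mathcal R}\Omega'$ is non zero. Given $g\in\bG'$, apply Proposition \ref{chain} at each index, with a place whose Frobenius is close enough to $g$. This gives \eqref{div}.
\end{proof}

\subsection{Galois images at saturated points}\label{img}

Fix a saturated point, with $\Omega$ uncountable, and put $\mathcal A=\mathcal A(\lambda)$. From now on $\Gamma$ denotes the ultraproduct of the $\Gamma_j$, and $\Gamma_\infty$ the image of $\bG_\infty$. The abelian group $\Gamma/\Gamma_\infty$ is an ultraproduct of open subgroups of the $\Z_{l_j}^\times$. Call the point \emph{exceptional} if it has characteristic zero and $l_j=2$ for almost all $j$. At a point which is not exceptional we have:
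\begin{itemize}
\item[(C)] every finite quotient of $\Gamma/\Gamma_\infty$ of order invertible in $\Omega$ is cyclic.
\end{itemize}
At an exceptional point, (C) holds for the subgroup which fixes $\sqrt{-1}$. This subsection applies equally to that subgroup.

Let $\mathbf G\subset GL(V)\times\mathbb G_m$ be the Zariski closure of the image of $(\rho,\kappa)$. For each toric idempotent $e$, it contains the torus of all $(1+(z-1)e,1)$. These tori generate a closed connected normal subgroup $\mathbf N$, whose linear span in $\End(V)$ is $\mathcal A$. It is reductive, since it acts faithfully and semisimply. Let $\mathbf T$ be a maximal torus of $\mathbf N$.

\begin{lemma}\label{vertex}
For every weight $\mu$ of $\mathbf T$ in $V$, there is a cocharacter $\nu$ such that $\langle\mu'-\mu,\nu\rangle>0$ for all the other weights $\mu'$.
\end{lemma}

\begin{proof}
Let $\nu_1,\dots,\nu_m$ be the cocharacters of $\mathbf T$ whose weights in $V$ lie in $\{0,1\}$. They generate a subtorus stable under the Weyl group, which is therefore a maximal torus of a connected normal subgroup. This subgroup contains all the tori which generate $\mathbf N$. So the $\nu_i$ generate $\mathbf T$, and they identify the weights with distinct vertices of the cube $\{0,1\}^m$. Take $\nu=\sum(-1)^{\langle\mu,\nu_i\rangle}\nu_i$.
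\end{proof}

Thus all weights are extremal. By highest weight theory, the weights of a simple $\mathbf N$-submodule of $V$ form one Weyl orbit and have multiplicity one. Non isomorphic simple submodules have no weight in common.

Fix a weight $\mu$, and write $V_0\otimes W$ for the $\mathbf N$-isotypic component containing it, with $V_0$ simple. Then $V_\mu\simeq W$. The stabilizer $\Gamma_1$ of this component has finite index in $\Gamma$, and $\mathrm{Ind}_{\Gamma_1}^\Gamma(V_0\otimes W)$ is a summand of $V$. By Clifford theory, $W$ is a semisimple projective representation of $\Gamma_1$. Let $\mathbf C$ be the Zariski closure of the image of $\Gamma_1$ in $PGL(W)\times\mathbb G_m$.

\begin{lemma}\label{diag}
The map $\Gamma_1\to\mathbf C$ is trivial on $\Gamma_1\cap\Gamma_\infty$, and $\mathbf C$ is diagonalizable. If \textup{(C)} holds, then $\mathbf C$ has a dense cyclic subgroup, and its preimage in $GL(W)\times\mathbb G_m$ is diagonalizable.
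\end{lemma}

\begin{proof}
A normal subgroup of $\mathbf C$ made of unipotent elements is trivial. Indeed its preimage in $GL(W)$ is triangularizable and acts semisimply, so it is diagonal. For $g\in\Gamma_1\cap\Gamma_\infty$, the semisimple part of $\rho(g)$ lies in $\mathcal A$, so the image of $g$ in $\mathbf C$ is unipotent. This proves the first statement.

Hence $\mathbf C$ is commutative, and its unipotent part is trivial for the same reason. Its group of components has order invertible in $\Omega$, and is a subgroup of a finite quotient of $\Gamma/\Gamma_\infty$. Under (C) it is cyclic, so $\mathbf C$ has a dense cyclic subgroup. The preimage of $\mathbf C$ is then topologically generated by one semisimple element and the scalars.
\end{proof}

\subsection{End of the proofs}\label{fin}

\begin{proof}[Proof of Theorem A]
Suppose that no $N$ works. By Lemma \ref{start} and Proposition \ref{satur}, there is a saturated point of degree $<D$ with $f(\ug)\neq0$, in a family where $G$ is constant. So $\rho$ contains no $\tau\oplus\tau\chi$.

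We first show that each space $W$ is irreducible. If it had two irreducible summands $W_1$ and $W_2$, the diagonalizable group $\mathbf C$ would have an eigenvector in $\mathrm{Hom}(W_1,W_2)$. So $W_2\simeq W_1\chi$ for a character $\chi$ of $\Gamma_1/(\Gamma_1\cap\Gamma_\infty)$. Extending $\chi$ to $\Gamma/\Gamma_\infty$ and inducing, we would find $\tau\oplus\tau\chi$ in $\rho$.

Next, one of the functions $(x,c)\mapsto\Delta_\epsilon(\det(X-x),c)$ is not identically zero on $\mathbf G^\circ$. If the point is not exceptional, every $W$ is a line by Lemma \ref{diag}. So the weights of $\mathbf T$ have multiplicity one, and $\Delta_1$ is non zero on $\mathbf T$.

If the point is exceptional, then $\kappa$ has infinite order, because $F$ is fixed and an open subgroup of $\Z_2^\times$ contains an integer $>1$. The commutators in $GL(W)$ of lifts of elements of $\mathbf C$ are roots of unity of bounded order. So the lifts of $\mathbf C^\circ$ are central, and hence scalar by Schur's lemma. A maximal torus of $\mathbf G^\circ$ containing $\mathbf T$ therefore acts on each $V_\mu$ by a single character. As $\kappa$ is non trivial on this torus and trivial on $\mathbf T$, no factor of $\Delta_2$ vanishes identically on it.

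Let $\widetilde F$ be the Galois closure of $F/\Q$, and let $\widetilde\Gamma\subset\Gamma$ be the subgroup of finite index which fixes it. Let $\gamma$ run over representatives of $\mathrm{Gal}(\overline F/F)\backslash\mathrm{Gal}(\overline F/E)$. Given $g\in\widetilde\Gamma$, apply Proposition \ref{gen} at each index, with a prime whose Frobenius is close enough to $g$. Since $N_0$ does not depend on the index, we get
\[
\prod_\gamma\Delta_\epsilon\bigl(\det(X-\rho(\gamma g\gamma^{-1})),\kappa(g)\bigr)=0.
\]
Choose a subgroup of finite index of $\widetilde\Gamma$ whose image under $\kappa$ and all the conjugates of $\rho$ has connected Zariski closure. Each factor is a non zero regular function on this irreducible variety. So their product cannot vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that no $N$ works. After extracting a subsequence of counterexamples, we may assume that $l$ is always odd, or that $2M$ is always zero, or that the $g_j$ always fix $\sqrt{-1}$. We get a saturated point of degree $\leq d-1-k$ with $f(\ug)\neq0$, together with $\mathcal E$ and $\omega$. It can be exceptional only in the third case, and we then replace $\Gamma$ by the subgroup fixing $\sqrt{-1}$. So (C) holds. We show that $\rho$ contains $\tau\oplus\dots\oplus\tau\kappa^k$, which is the required contradiction.

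Call a triple $(x,c,y)\in\End(V)\times\Omega\times\mathcal E$ \emph{good} if $\prod_{j=0}^k(X-c^jy)$ divides $\det(X-x)$. In that case $y$ is a root of $\det(X-x)$. By \eqref{div} and Zorn's lemma, the image of $\Gamma$ lies in a maximal multiplicative monoid $\mathbf M$ of good triples. Goodness is homogeneous in $(x,y)$, and is a Zariski closed condition on every subspace of finite dimension. By maximality, $\mathbf M$ contains the triples $(z,1,z)$, and the closure of each of its subsets which lies in a subspace of finite dimension.

This applies to the cyclic group generated by a unit of $\mathbf M$. So every element of $\mathbf N$ lifts to a unit of $\mathbf M$. Lift a topological generator $\theta$ of $\mathbf T$, and take the semisimple part. It has the form $(\theta,1,\sum_\mu\mu(\theta)\varepsilon_\mu)$, where the $\varepsilon_\mu\in\mathcal E$ are orthogonal idempotents with sum $1$. Taking closures, $\mathbf M$ contains this triple for every $\theta\in\mathbf T$.

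Choose $\mu$ with $\varepsilon=\varepsilon_\mu\neq0$, and let $e$ be the projector onto $V_\mu$. Take $\theta=\nu(z)$, with $\nu$ as in Lemma \ref{vertex}, and divide by $z^{\langle\mu,\nu\rangle}$. We get a polynomial path $m(z)=(x(z),1,y(z))$ in $\mathbf M$ with
\[
m(1)=1,\qquad m(0)=(e,1,\varepsilon),\qquad x(z)e=e.
\]

Let $g\in\Gamma_1$. Multiplying its image by a lift of a suitable element of $\mathbf N$, we obtain a unit $u=(x,\kappa(g),y)$ of $\mathbf M$ such that $x$ normalizes $\mathbf T$ and fixes $\mu$. Then $x$ commutes with $e$, and it acts on $V_\mu\simeq W$ by a lift of the image of $g$ in $PGL(W)$. We have
\[
m(0)\,u^{-1}m(z)\,u\,m(0)=(e,1,\beta(z)),\qquad\beta(z)=\varepsilon y^{-1}y(z)y\varepsilon.
\]
So $\beta\in\varepsilon\mathcal E\varepsilon[z]$ is a root of a power of $X(X-1)$, and $\beta(1)=\varepsilon$. Its spectral idempotent for the eigenvalue $0$, taken in $\varepsilon\mathcal E\varepsilon[z]$, is divisible by $z-1$. Being idempotent, it is divisible by every power of $z-1$, so it is zero. Thus $\beta(0)=(\varepsilon y^{-1}\varepsilon)(\varepsilon y\varepsilon)$ is invertible in $\varepsilon\mathcal E\varepsilon$, and $\varepsilon y\varepsilon$ is not nilpotent.

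The triple $m(0)\,u\,m(0)=(xe,\kappa(g),\varepsilon y\varepsilon)$ is good. Let $\alpha$ be a non zero eigenvalue of $\varepsilon y\varepsilon$. Then $\prod_{j=0}^k(X-\kappa(g)^j\alpha)$ divides the characteristic polynomial of $x$ on $W$. The existence of such a chain of eigenvalues is a closed condition on $PGL(W)\times\mathbb G_m$. So it holds at a topological generator of $\mathbf C$.

By Lemma \ref{diag}, $W$ is a sum of characters of the preimage of $\mathbf C$. These characters, and their twists by powers of $\kappa$, agree on the scalars, so they are determined by their values at a lift of this generator. Hence $W$ contains $\chi\oplus\chi\kappa\oplus\dots\oplus\chi\kappa^k$ for some $\chi$. We take $\tau=\mathrm{Ind}_{\Gamma_1}^\Gamma(V_0\otimes\chi)$.
\end{proof}

\begin{proof}[Proof of the corollary]
Let $T=\det(T_{v_{ij},1})$, where the Frobenius at $v_{ij}$ is close to $g_ig_j$. This operator is close to $\delta(\ug)$.

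In (1), choose $\ug$ so that the $\overline\rho_{\mathfrak m}(g_j)$ form a basis of the matrix algebra. Then $T\notin\mathfrak m$, so the torsion vanishes at $\mathfrak m$, and so does $H^i(\Sh_K,V_\xi/l)$ for $i\neq D$.

In (2), choose $\ug$ which realizes $c$. Then $T$ acts on the given class by an element of valuation $c$.

In (3), every class modulo $l^m$ comes from a finite level and is killed by an open ideal. So Theorem A shows that $\delta(\ug)^N$ acts on it by zero, and we pass to the limit over $m$.
\end{proof}

\end{document}
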